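\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sp}{\Sigma^{\mathrm{par}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\title[Aspherical parameters for wreath products]{On aspherical parameters of the symplectic reflection algebra of a wreath product}
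\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite subgroup of $\mathrm{SL}_2(\CC)$, and let $\HH_n$ be the symplectic reflection algebra of $S_n\ltimes\Gamma^n$. We find all parameters at which some non-zero $\HH_n$-module has no invariant vector. They form a finite union of hyperplanes, described by affine roots and rectangular Young diagrams. This proves a conjecture of Etingof, previously known for cyclic $\Gamma$ and for $n=1$, and it decides when the spherical subalgebra has finite global dimension. The main step shows that the aspherical locus has pure codimension one. It uses a determinant on the cocenter, which we compute from a Koszul complex.
\end{abstract}

\maketitle
\tableofcontents

\part{Preliminaries}

\section{Introduction}

\subsection{Background}
Etingof and Ginzburg \cite{EG} attached a family of algebras $\HH_c$ to every finite subgroup $G$ of a symplectic group $\mathrm{Sp}(V)$. Let $e\in\CC G$ be the averaging idempotent. The spherical subalgebra $e\HH_ce$ quantizes $V^*/G$. The functor $M\mapsto eM$ is a Morita equivalence unless it kills a non-zero module, in which case $c$ is called \emph{aspherical}. Such parameters are the counterpart of singular infinitesimal characters in Beilinson--Bernstein theory.

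For the wreath products $\Gamma_n=S_n\ltimes\Gamma^n$, with $\Gamma\subset\mathrm{SL}_2(\CC)$ finite, the following is known:
\begin{itemize}
\item \cite{CBH} finds the aspherical parameters for $n=1$;
\item \cite{GS} and \cite{BE} find them for trivial $\Gamma$;
\item \cite{DG} finds them for cyclic $\Gamma$, from the norms of generalized Jack polynomials in standard modules;
\item \cite{Et} produces aspherical hyperplanes for every $\Gamma$ from the finite-dimensional modules of \cite{EM}, and conjectures that there are no other aspherical parameters;
\item \cite{BL} makes a related conjecture for quantized quiver varieties, and \cite{Lo21} proves localization theorems for quivers of finite and affine type $A$.
\end{itemize}
As far as we know, Etingof's conjecture has remained open for non-cyclic $\Gamma$, that is, in types $D$ and $E$. There the algebra has no triangular decomposition, so standard modules are not available.

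This article proves the conjecture for all $\Gamma$. Parts of our argument resemble that of Chan and Zhou \cite{CZ}. They compute Ext-groups of Speh modules of the graded Hecke algebra by proving that the differentials in the Koszul complex of \cite{Ch} vanish, with Jucys--Murphy elements and rectangular Young diagrams as the combinatorial input. We use similar tools for symplectic reflection algebras and apply them in families of parameters.

\subsection{Main results}
Assume that $\Gamma$ is non-trivial. By the McKay correspondence, its irreducible representations $\rho_0,\ldots,\rho_r$ label the simple roots of an affine root system. Here $\rho_0$ is trivial, $\delta=(\dim\rho_a)_a$ is the minimal imaginary root, and the finite root system consists of the roots $\alpha$ with $\alpha_0=0$. The algebra $\HH_n(k,\lambda)$ of $\Gamma_n$ depends on $k\in\CC$ and on $\lambda\in\CC^{r+1}$ with $\lambda\cdot\delta=1$; see Section \ref{ss relations}. The following prediction is made in \cite[Section 5]{Et}.

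\begin{conjecture}[Etingof]\label{conj}
The parameter $(k,\lambda)$ is aspherical for $\Gamma_n$ if and only if one of the following holds:
\begin{enumerate}
\item $k=-a/b$ for integers $1\leq a<b\leq n$;
\item $\lambda\cdot\alpha+km+N=0$ for a root $\alpha$ of the finite root system and integers $m,N$ with
\[ |m|\leq n-1,\qquad 0\leq N\leq\sqrt{n+\frac{m^2}{4}}+\frac m2-1 .\]
\end{enumerate}
\end{conjecture}

The ``if'' direction is proved in \cite{Et}. Our contribution is the ``only if'' direction.

\begin{theorem}\label{intro main} (=Theorem \ref{thm main} + Corollary \ref{cor gldim})
Conjecture \ref{conj} holds for all $\Gamma$ and all $n$. Hence $e\HH_n(k,\lambda)e$ has finite global dimension exactly when neither (1) nor (2) holds.
\end{theorem}

The difficulty is to exclude components of codimension at least two, such as isolated points. For other finite groups these do occur (Example \ref{ex isolated}). We exclude them by a result on arbitrary $G$. Let $\Sigma$ be the set of aspherical parameters. Let $\Sp$ be the set of parameters which are aspherical for the stabilizer of some non-zero vector.

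\begin{theorem}\label{intro det} (=Theorem \ref{thm det})
Put $Z=(SV)^G$. Suppose that $\dim Z/\{Z,Z\}$ is the number of conjugacy classes of elements $g\in G$ with $V^g=0$. Then there is a non-zero polynomial $D$ in the parameters such that
\[ \Sigma=\Sp\cup\{D=0\}.\]
\end{theorem}

Wreath products satisfy the hypothesis by a theorem of Etingof and Schedler \cite{ES}. It then remains to find the modules which exist along a whole hypersurface. Write $U_\beta=\bigoplus_a\rho_a^{\oplus\beta_a}$, and let $\pi_{(l^d)}$ be the irreducible $S_n$-module of the rectangle with $l$ columns and $d$ rows.

\begin{theorem}\label{intro class} (=Theorem \ref{thm class})
Let $Y$ be an irreducible hypersurface in the parameter space. Let $M$ be a finite-dimensional $\Gamma_n$-module which extends to a simple $\HH_n(k,\lambda)$-module for a Zariski dense set of points of $Y$. Then there are a positive real root $\beta$ and a factorization $n=ld$ such that
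\[ Y=\{\lambda\cdot\beta=k(l-d)\},\qquad M\cong\pi_{(l^d)}\otimes U_\beta^{\otimes n}.\]
\end{theorem}

\subsection{Strategy for proving Theorem \ref{intro det}}
Every bimodule $B$ has a Koszul complex $\Hom_G(\bigwedge^\bullet V,B)$. For $B=\HH$, its top cohomology is the cocenter $\HH/[\HH,\HH]$. In \cite{CZ} the differentials are identically zero. In our setting they become zero, for reasons of parity, once a contractible subcomplex is removed. This form of vanishing survives deformation (Lemma \ref{lem vanish}). Together with a spanning argument, it shows that the cocenter is a free module over the ring of parameters.

The hypothesis of Theorem \ref{intro det} implies that the image of $\HH e\HH$ in this free module has as many generators as the module has basis vectors. So the cocenter of $\HH/\HH e\HH$ is the cokernel of a square matrix, and $D$ is its determinant. Outside $\Sp$ the algebra $\HH_c/\HH_ce\HH_c$ is finite-dimensional, and so it is zero exactly when its cocenter is zero.

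\subsection{Strategy for proving Theorems \ref{intro class} and \ref{intro main}}
Trace identities show that $Y$ is a hyperplane which crosses $\{k=0\}$. Our basis of the cocenter shows that the character of $M$ has no pole there. Hence $M$ degenerates to a module $X\otimes U_\beta^{\otimes n}$ at $k=0$. We apply the vanishing of differentials a second time, now with $B=\End M$. It shows that the Ext-groups do not jump in the degeneration, which forces $X$ to be irreducible. A Jucys--Murphy element then shows that the Young diagram of $X$ has only one corner.

The module $\pi_{(l^d)}\otimes U_\beta^{\otimes n}$ has no invariant vector exactly when $\beta_0<d$. This inequality gives the bound on $N$ in Conjecture \ref{conj}, and Theorem \ref{intro main} follows by induction on $n$.

\subsection{Organization}
Sections \ref{s sra} and \ref{s wreath} fix notation and state the results that we quote. Section \ref{s vanish} treats the vanishing of differentials. Section \ref{s cocenter} gives a basis of the cocenter, and Section \ref{s det} constructs $D$. Section \ref{s ext} computes Ext-groups near $k=0$, and Section \ref{s rect} classifies the modules along hypersurfaces. Conjecture \ref{conj} is proved in Section \ref{s proof}.

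\subsection{Acknowledgment of sources}
Several earlier ideas enter. Koszul resolutions and a parity argument are used for the Hochschild cohomology of symplectic reflection algebras in \cite{EG}, building on \cite{AFLS}. The dimension of the cocenter at each fixed parameter was found in \cite{KT}. Poisson traces are used to control finite-dimensional modules in \cite{ES}, and a determinant on a cocenter appears for affine Hecke algebras in \cite{CH}. The modules in Theorem \ref{intro class}, and their Ext-groups in low degrees at $k=0$, come from \cite{EM}. The need for rectangles in first-order deformations is shown in \cite{Ga}, and finite-dimensional simple modules are counted in \cite{BL}. Thus Theorem \ref{intro class} is close to known results, although we prove it directly. The main new step is Theorem \ref{intro det}.

\section{Preliminaries for symplectic reflection algebras}\label{s sra}

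\subsection{Symplectic reflection algebras}
Let $(V,\omega)$ be a complex symplectic space of dimension $2n$, and let $G\subset\mathrm{Sp}(V)$ be finite. An element $g$ is \emph{elliptic} if $V^g=0$, and $\epsilon=\epsilon(G)$ denotes the number of elliptic conjugacy classes. An element $s$ is a \emph{reflection} if $1-s$ has rank $2$. In that case $\omega_s$ is the form which equals $\omega$ on $(1-s)V$ and has kernel $V^s$.

Let $\mathfrak c$ be the space of conjugation-invariant functions $s\mapsto c_s$ on the reflections, and let $R=\CC[\mathfrak c]$. Put
\[ \kappa(u,v)=\omega(u,v)+\sum_s c_s\,\omega_s(u,v)\,s\in RG\qquad(u,v\in V).\]

\begin{definition}
The algebra $\HH_R$ is the quotient of $(R\otimes TV)\rtimes G$ by the relations $[u,v]=\kappa(u,v)$. For a commutative $R$-algebra $A$, put $\HH_A=A\otimes_R\HH_R$. The specialization at $c\in\mathfrak c$ is written $\HH_c$ or $\HH_c(G,V)$.
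\end{definition}

Let $F_\bullet$ be the filtration in which $V$ has degree $1$ and $RG$ has degree $0$. For $f\in SV$, let $\tilde f\in\HH_R$ be its symmetrization. By the PBW theorem \cite[Theorem 1.3]{EG}, we have $\operatorname{gr}\HH_R=(R\otimes SV)\rtimes G$, and
\begin{equation}\label{eq pbw}
R\otimes SV\otimes\CC G\longrightarrow\HH_R,\qquad f\otimes g\mapsto\tilde fg
\end{equation}
is bijective. This map is equivariant for conjugation by $G$. At $c=0$ we obtain the simple algebra $\mathcal W\rtimes G$, where $\mathcal W$ is the Weyl algebra of $V$.

Put $\overline\HH_c=\HH_c/\HH_ce\HH_c$. Then $\Sigma=\{c:\overline\HH_c\neq0\}$.

\subsection{Koszul-type complexes}
Let $B$ be a bimodule over the $A$-algebra $\HH_A$, with $G$ acting by conjugation. Define
\begin{equation}\label{eq koszul}
C^i(B)=\Hom_G\big(\textstyle\bigwedge^iV,B\big),\qquad
(d\eta)(v_0,\ldots,v_i)=\displaystyle\sum_{j=0}^i(-1)^j\big[v_j,\eta(v_0,\ldots,\widehat{v_j},\ldots,v_i)\big].
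\end{equation}
For $B=\Hom_A(M,M')$ the terms are $\Hom_{AG}(M\otimes\bigwedge^iV,M')$, as in \cite{Ch,CZ}.

\begin{proposition}\label{prop koszul}
\begin{enumerate}
\item $C^\bullet(B)$ is a complex.
\item Its cohomology in degree $2n$ is $B/[\HH_A,B]$.
\item If $A$ is a field and $B=\Hom_A(M,M')$, its cohomology in degree $i$ is $\Ext^i_{\HH_A}(M,M')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\iota_s$ be the contraction of $\bigwedge V$ with $\omega_s$. Since $(1-s)V$ is a plane,
\begin{equation}\label{eq contraction}
\iota_s\big(\textstyle\bigwedge V\big)\subset\bigwedge V^s .
\end{equation}
From $[\operatorname{ad}u,\operatorname{ad}v]=\operatorname{ad}\kappa(u,v)$ we get $d^2\eta=\pm\sum_sc_s[s,\eta\circ\iota_s]$. This is zero by \eqref{eq contraction} and the equivariance of $\eta$, which proves (1).

The group $G$ acts trivially on $\bigwedge^{2n}V$. So the top cohomology is $(B/[V,B])^G\cong B/([V,B]+[\CC G,B])$. Since $V$ and $G$ generate $\HH_A$, this proves (2).

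For (3), give the projective modules $P_i=\HH_A\otimes_{AG}(M\otimes\bigwedge^iV)$ the differential
\[ h\otimes m\otimes v_1\wedge\cdots\wedge v_i\mapsto\sum_j(-1)^{j+1}(hv_j\otimes m-h\otimes v_jm)\otimes v_1\wedge\cdots\widehat{v_j}\cdots\wedge v_i .\]
Its square is zero by \eqref{eq contraction}. Filter $P_i$ by $i$ plus the degree of $h$. The associated graded complex is the usual Koszul resolution $SV\otimes M\otimes\bigwedge^\bullet V$. Hence $P_\bullet$ resolves $M$, and $\Hom_{\HH_A}(P_\bullet,M')=C^\bullet(B)$.
\end{proof}

\subsection{Parabolic subgroups}
For $\xi\in V^*$, let $G_\xi$ be its stabilizer and $e_\xi$ the averaging idempotent of $G_\xi$. Restricting $c$ to $G_\xi$ defines $\HH_c(G_\xi,V)$. Thus $\Sp$ consists of the $c$ which are aspherical for $(G_\xi,V)$ for some $\xi\neq0$.

Fix $c$. Let $\mathbf H$ be the graded $\CC[\hbar]$-algebra defined like $\HH_c$, but with relations $[u,v]=\hbar\,\kappa(u,v)$ and $\deg\hbar=2$. Let $\mathbf H_\xi$ be the same algebra for $(G_\xi,V)$. Let $\mathbf H^{\wedge\xi}$ be the completion of $\mathbf H$ at the ideal generated by $\hbar$ and by lifts of the invariant polynomials vanishing at $\xi$.

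\begin{theorem}\cite[Theorem 1.2.1]{Lo12}\label{thm losev}
There is a $\CC[[\hbar]]$-algebra isomorphism $\mathbf H^{\wedge\xi}\cong\mathrm{Mat}_{[G:G_\xi]}(\mathbf H_\xi^{\wedge0})$ which reduces modulo $\hbar$ to the natural isomorphism for the completed skew group algebras.
\end{theorem}

The next statement is the analogue of \cite[Theorem 4.1]{BE}. It is a known consequence of Theorem \ref{thm losev}, and we recall how it follows.

\begin{proposition}\label{prop parabolic}
We have $\Sp\subset\Sigma$. If $c\notin\Sp$, then $\overline\HH_c$ is finite-dimensional.
\end{proposition}

\begin{proof}
Put $\mathbf Q=\mathbf H/\mathbf He\mathbf H$. Its quotient by the $\hbar$-torsion is a graded free $\CC[\hbar]$-module, whose fibre at $\hbar=1$ is $\overline\HH_c$. Let $Q$ be the fibre at $\hbar=0$. It is a graded quotient of $SV\rtimes G$, and $\dim Q=\dim\overline\HH_c$. Define $\mathbf Q_\xi$ and $Q_\xi$ in the same way from $\mathbf H_\xi$ and $e_\xi$.

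We complete a noetherian ring at a polycentral ideal. By the Artin--Rees property, completion is therefore exact on finitely generated modules. So $\mathbf Q^{\wedge\xi}$ is the quotient of $\mathbf H^{\wedge\xi}$ by the ideal generated by $e$, and completion commutes with the passage from $\mathbf Q$ to $Q$.

Under Theorem \ref{thm losev}, the idempotent $e$ is conjugate to $\mathrm{diag}(e_\xi,0,\ldots,0)$ modulo $\hbar$. As $\hbar$ lies in the Jacobson radical, the two idempotents are conjugate. Hence $Q^{\wedge\xi}$ is a matrix algebra over $Q_\xi^{\wedge0}$. Since $Q_\xi$ is graded, $Q_\xi^{\wedge0}$ vanishes only if $Q_\xi$ does.

Thus the support of the finite $(SV)^G$-module $Q$ consists of the orbits of those $\xi$ for which $c$ is aspherical for $(G_\xi,V)$. Both claims follow.
\end{proof}

\section{Preliminaries for wreath products}\label{s wreath}

\subsection{Roots and relations}\label{ss relations}
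Let $L=\CC^2$, with a basis $x,y$ such that $\omega(x,y)=1$. Let $\Gamma\subset\mathrm{SL}(L)$ be finite and non-trivial. A vector $\beta\in\mathbb Z_{\geq0}^{r+1}$ is a \emph{positive real root} if
\begin{equation}\label{eq root}
2\dim\End_\Gamma(U_\beta)-\dim\Hom_\Gamma(L\otimes U_\beta,U_\beta)=2 .
\end{equation}
These are the vectors $\alpha+N\delta$, where $\alpha$ is a finite root, $N=\beta_0\geq0$, and $\alpha$ is positive if $N=0$.

The group $\Gamma_n$ acts on $V=L^{\oplus n}$. For $u\in L$ and $\gamma\in\Gamma$, write $u_i$ and $\gamma_i$ for their copies in position $i$. The reflections are the elements $\gamma_i$ with $\gamma\neq1$ and the elements $s_{ij}^\gamma=\gamma_js_{ij}\gamma_j^{-1}$, where $s_{ij}$ is a transposition. Denote the values of $c$ on them by $c_\gamma$ and $-2k$ respectively. Put
\[ \Lambda=1+\sum_{\gamma\neq1}c_\gamma\gamma,\qquad\lambda_a=|\Gamma|^{-1}\tr_{\rho_a}(\Lambda).\]
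This identifies $\mathfrak c$ with $\{(k,\lambda):\lambda\cdot\delta=1\}$. The relations of $\HH_n(k,\lambda)$ are
\begin{align}
[u_i,v_i]&=\omega(u,v)\Big(\Lambda_i-k\sum_{j\neq i}\sum_{\gamma\in\Gamma}s_{ij}^\gamma\Big),\label{eq rel1}\\
[u_i,v_j]&=k\sum_{\gamma\in\Gamma}\omega(\gamma u,v)\,s_{ij}^\gamma\qquad(i\neq j).\label{eq rel2}
\end{align}
For $n=1$ the algebra does not involve $k$, and we denote it by $\mathbb A_\lambda$. We still keep $k$ as a coordinate, so that the aspherical sets $\Sigma_n$ of the groups $\Gamma_n$ all lie in the same space $\mathfrak c$. Note that $\HH_n(0,\lambda)=\mathbb A_\lambda^{\otimes n}\rtimes S_n$.

\subsection{Some known results}

\begin{theorem}\cite[Theorem 7.4]{CBH}\label{thm cbh}
The finite-dimensional simple $\mathbb A_\lambda$-modules are in bijection with the simple roots $\beta$ of the root system formed by the real roots orthogonal to $\lambda$. The module attached to $\beta$ restricts to $U_\beta$ on $\Gamma$.
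\end{theorem}

With $\Gamma$ replaced by the trivial group, \eqref{eq rel1} and \eqref{eq rel2} define the rational Cherednik algebra $\HH_k(S_n)$.

\begin{theorem}\cite[Corollary 4.2]{BE}\label{thm type A}
The parameter $k$ is aspherical for $\HH_k(S_n)$ if and only if $k=-a/b$ for integers $1\leq a<b\leq n$.
\end{theorem}

Let $\mathcal E_n\subset\mathfrak c$ be the union of the hyperplanes on which $k$ takes one of these values.

\begin{lemma}\label{lem par}
For the group $\Gamma_n$ we have $\Sp=\mathcal E_n\cup\Sigma_1\cup\cdots\cup\Sigma_{n-1}$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts freely on $L^*\setminus\{0\}$. So the stabilizers of non-zero vectors are, up to conjugacy, the groups $\Gamma_m\times S_{p_1}\times\cdots\times S_{p_t}$ with $m<n$ and $m+\sum p_j=n$. The corresponding algebra is $\HH_m(k,\lambda)\otimes\bigotimes_j\HH_k(S_{p_j})$. Its averaging idempotent generates the unit ideal if and only if this is so in every factor. Now use Theorem \ref{thm type A}.
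\end{proof}

The last result that we quote was conjectured by Alev.

\begin{theorem}\cite{ES}\label{thm es}
Let $Z=(SV)^{\Gamma_n}$, with the Poisson bracket defined by $\omega$. Then $Z/\{Z,Z\}$ has the same dimension as the cocenter of $\mathcal W^{\Gamma_n}$. By \cite{AFLS}, this dimension is $\epsilon(\Gamma_n)$.
\end{theorem}

\subsection{Jucys--Murphy elements}\label{ss jm}
Let $J_n=\sum_{j<n}s_{jn}$. For a partition $\mu$ of $n$, the restriction of the irreducible module $\pi_\mu$ to $S_{n-1}$ is multiplicity free, with one summand for each corner of $\mu$. The element $J_n$ acts on this summand by the content of the corner, that is, its column index minus its row index \cite{OV}. Different corners have different contents. A diagram has a single corner exactly when it is a rectangle $(l^d)$, and then that corner has content $l-d$.

For an $S_n$-module $X$, let $\Gamma_n$ act on $X\otimes U_\beta^{\otimes n}$, with $S_n$ acting on $X$ and permuting the other factors.

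\begin{lemma}\label{lem jm}
Let $\chi$ be the character of $X\otimes U_\beta^{\otimes n}$. If $w\in S_{n-1}$ has $t$ cycles on $\{1,\ldots,n-1\}$, then
\[ \chi\big(w\,\kappa(x_n,y_n)\big)=|\Gamma|\,(\dim U_\beta)^{t}\,\tr_X\big(w(\lambda\cdot\beta-kJ_n)\big).\]
\end{lemma}

\begin{proof}
We have $\tr_{U_\beta}\Lambda=|\Gamma|\,\lambda\cdot\beta$, and so $\chi(w\Lambda_n)=|\Gamma|(\lambda\cdot\beta)(\dim U_\beta)^t\tr_X(w)$. Since $\gamma_n$ commutes with $w$, the element $ws_{jn}^\gamma$ is conjugate to $ws_{jn}$. The latter has $t$ cycles on $\{1,\ldots,n\}$, so $\chi(ws_{jn}^\gamma)=(\dim U_\beta)^t\tr_X(ws_{jn})$. Substitute these values in \eqref{eq rel1}.
\end{proof}

\begin{lemma}\label{lem invariants}
For $n=ld$, the module $\pi_{(l^d)}\otimes U_\beta^{\otimes n}$ has no non-zero $\Gamma_n$-invariant vector if and only if $\beta_0<d$.
\end{lemma}

\begin{proof}
The space of invariants is $(\pi_{(l^d)}\otimes(\CC^{\beta_0})^{\otimes n})^{S_n}$. Apply Schur--Weyl duality.
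\end{proof}

\part{The cocenter and the aspherical locus}

In this part, $G$ is an arbitrary finite subgroup of $\mathrm{Sp}(V)$.

\section{Vanishing of differentials}\label{s vanish}

\begin{lemma}\label{lem vanish}
Let $(A,\mm)$ be a local $\CC$-algebra with residue field $\CC$, and let $C^\bullet$ be a bounded complex of free $A$-modules. Assume that $\mm$ is nilpotent or that all ranks are finite. Suppose that $\bar C^\bullet=C^\bullet/\mm C^\bullet$ has no cohomology in odd degrees. Then the differentials of $C^\bullet$ vanish modulo a contractible subcomplex, and $H^i(C^\bullet)$ is free of rank $\dim H^i(\bar C^\bullet)$.
\end{lemma}

\begin{proof}
Write $\bar C^i=d\bar P^{i-1}\oplus\bar E^i\oplus\bar P^i$, where $\bar P^i$ is a complement to the cocycles and $\bar E^i$ is a space of cocycles mapping isomorphically onto $H^i(\bar C^\bullet)$. Lift bases of $\bar P^i$ and $\bar E^i$ to $C^i$, and let $P^i$ and $E^i$ be their spans.

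Under either assumption, any lift of a basis of $\bar C^i$ is a basis of $C^i$. Hence $C^i=dP^{i-1}\oplus E^i\oplus P^i$, and $d$ is injective on $P^{i-1}$. So $P\oplus dP$ is a contractible subcomplex. The quotient complex has terms $E^i$. These are zero for odd $i$, so all its differentials vanish.
\end{proof}

Our first application needs the following computation from \cite{AFLS}.

\begin{proposition}\label{prop weyl}
The complex $C^\bullet(\mathcal W\rtimes G)$ has no cohomology in odd degrees. Its cohomology in degree $2n$ has dimension $\epsilon$.
\end{proposition}

\begin{proof}
At $c=0$ the operators $\operatorname{ad}v$ commute. Our complex is the $G$-invariant part of $\bigoplus_g\Hom(\bigwedge^\bullet V,\mathcal Wg)$. Fix $g$, and split $V$ into orthogonal $g$-stable symplectic planes. The summand of $g$ is then the tensor product of the corresponding complexes for these planes.

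If $g$ is trivial on a plane, that factor is the polynomial de Rham complex of the plane. Its cohomology is $\CC$, in degree $0$. Otherwise $1-g$ is invertible on the plane, and the leading term of $\operatorname{ad}v$ is multiplication by $v-gv$. The associated graded complex is then the Koszul complex of a regular sequence. So the cohomology is $\CC$, in degree $2$.

Thus the summand of $g$ has one-dimensional cohomology, in the even degree $\operatorname{rank}(1-g)$. In degree $2n$ the classes of the elliptic elements form a basis, which $G$ permutes by conjugation.
\end{proof}

\section{A basis for the cocenter}\label{s cocenter}

For an algebra $H$, write $T(H)=H/[H,H]$. By right exactness, $T(\HH_A)=A\otimes_RT(\HH_R)$.

\begin{lemma}\label{lem fixed}
Let $g\in G$, and let $s$ be a reflection with $V^g\not\subset V^s$. Then $\dim V^{sg}<\dim V^g$.
\end{lemma}

\begin{proof}
The group $G$ lies in a maximal compact subgroup of $\mathrm{Sp}(V)$, so it acts linearly for a quaternionic structure on $V$. The space $(1-s)V$ is a quaternionic line. Taking $\omega$-orthogonal complements in the hypothesis gives $(1-s)V\not\subset(1-g)V$. Hence these two quaternionic subspaces meet in zero.

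If $sgv=v$, then $gv-v=s^{-1}v-v$ lies in both of them. So $V^{sg}=V^g\cap V^s$, which is a proper subspace of $V^g$.
\end{proof}

\begin{theorem}\label{thm cocenter}
Representatives $g_1,\ldots,g_\epsilon$ of the elliptic conjugacy classes form a basis of the $R$-module $T(\HH_R)$.
\end{theorem}

\begin{proof}
We first show that they span. Consider $\tilde fg$ with $f\in S^pV$. We argue by induction on the pair $(p,\dim V^g)$, ordered lexicographically. Since $V=V^g\oplus(1-g)V$, two cases suffice.
\begin{enumerate}
\item Case 1: $f=(v-gv)f'$. Then $\tilde fg\equiv[v,\tilde f'g]$ modulo $F_{p-1}$, and the induction hypothesis applies.
\item Case 2: $0\neq f\in S^p(V^g)$. If $V^g=0$, then $p=0$ and $g$ is conjugate to some $g_i$. Otherwise choose $0\neq u\in V^g$. The space $V^g$ is symplectic, so $\{u,\cdot\}$ is a non-zero directional derivative on $S(V^g)$. Hence $f=\{u,f'\}$ for some $f'\in S^{p+1}(V^g)$. As $g$ commutes with $u$, the Leibniz rule gives
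\[ [u,\tilde f'g]=[u,\tilde f']g\equiv\tilde fg+\sum_{s:\,su\neq u}\tilde f_s\,sg\pmod{F_{p-1}} \]
for some $f_s\in R\otimes S^pV$. Here we used that $\omega_s(u,\cdot)=0$ when $su=u$. By Lemma \ref{lem fixed}, the induction hypothesis applies to every term $\tilde f_s\,sg$.
\end{enumerate}

So $R^\epsilon\to T(\HH_R)$ is surjective. Let $\mm$ be the ideal of the point $c=0$, and let $A=R/\mm^j$. By \eqref{eq pbw}, $C^\bullet(\HH_A)$ is a complex of free $A$-modules with reduction $C^\bullet(\mathcal W\rtimes G)$. Lemma \ref{lem vanish} and Propositions \ref{prop weyl} and \ref{prop koszul}(2) show that $T(\HH_A)$ is free of rank $\epsilon$. The surjection $A^\epsilon\to T(\HH_A)$ is therefore bijective. Thus the kernel of $R^\epsilon\to T(\HH_R)$ lies in $\bigcap_j\mm^jR^\epsilon=0$.
\end{proof}

\section{A determinant for the aspherical locus}\label{s det}

\subsection{Construction of the determinant}
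Let $Z=(SV)^G$. We consider the condition
\begin{equation}\label{eq P}
\dim Z/\{Z,Z\}=\epsilon(G).
\end{equation}

\begin{lemma}\label{lem spherical}
Suppose that the homogeneous elements $f_1,\ldots,f_t\in Z$ span $Z/\{Z,Z\}$. Then $\tilde f_1e,\ldots,\tilde f_te$ generate the image of $\HH_Re\HH_R$ in $T(\HH_R)$ as an $R$-module.
\end{lemma}

\begin{proof}
We have $heh'=eh'he$ in $T(\HH_R)$, so this image is the image of $e\HH_Re$. By \eqref{eq pbw}, the space $eF_pe$ is spanned over $R$ by the elements $\tilde fe$, where $f\in Z$ has degree at most $p$.

Let $f,f'\in Z$ be homogeneous of degrees $p,p'$. We recall why the symbol of $[\tilde f,\tilde f']$ does not depend on $c$ (cf.\ \cite[Section 2]{EG}). The element $\tilde f$ commutes with $G$, and $[\tilde f,V]\subset F_{p-1}$. Hence $[\tilde f,F_q]\subset F_{p+q-2}$, and likewise for $\tilde f'$. By the Jacobi identity, the symbol of $[\tilde f,\tilde f']$ in degree $p+p'-2$ is central in $(R\otimes SV)\rtimes G$. It therefore has no component along any $g\neq1$. By the Leibniz rule, its component along $1$ is $\{f,f'\}$.

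It follows that $\widetilde{\{f,f'\}}\,e\equiv[\tilde fe,\tilde f'e]$ modulo $eF_{p+p'-3}e$. The lemma follows by induction on the degree.
\end{proof}

\begin{definition}
Assume \eqref{eq P}, and choose homogeneous $f_1,\ldots,f_\epsilon$ which span $Z/\{Z,Z\}$. By Theorem \ref{thm cocenter}, there are unique $a_{ij}\in R$ with $\tilde f_ie=\sum_ja_{ij}g_j$ in $T(\HH_R)$. Put $D=\det(a_{ij})$.
\end{definition}

\begin{theorem}\label{thm det}
Assume \eqref{eq P}. Then $D\neq0$ and $\Sigma=\Sp\cup\{D=0\}$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm cocenter} and Lemma \ref{lem spherical}, $T(\overline\HH_c)$ is the quotient of $\CC^\epsilon$ by the rows of the matrix $(a_{ij}(c))$. Hence
\[ D(c)=0\iff T(\overline\HH_c)\neq0 .\]
In particular $\{D=0\}\subset\Sigma$. Since $\HH_0$ is simple, $D(0)\neq0$. We also have $\Sp\subset\Sigma$ by Proposition \ref{prop parabolic}.

Conversely, let $c\in\Sigma\setminus\Sp$. By the same proposition, $\overline\HH_c$ is a non-zero finite-dimensional algebra. The character of its regular representation is a non-zero linear form on $T(\overline\HH_c)$. So $D(c)=0$.
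\end{proof}

\begin{example}\label{ex rank one}
Let $G=\{1,s\}$, with $s=-1$ on $\CC^2$, so that $[x,y]=1+cs$. In the cocenter we have $1=-cs$, and so $e=\frac{1-c}2s$. Thus $D=\frac{1-c}2$. At $c=1$ the sign character extends to a module with $x=y=0$.
\end{example}

\subsection{Hyperplanes}

\begin{definition}
Let $Y\subset\mathfrak c$ be an irreducible hypersurface. A finite-dimensional $G$-module $M$ \emph{persists along} $Y$ if it extends to a simple $\HH_c$-module for all $c$ in a Zariski dense subset of $Y$.
\end{definition}

\begin{lemma}\label{lem persists}
\begin{enumerate}
\item If some module persists along $Y$, then $Y$ is an affine hyperplane.
\item Assume \eqref{eq P}, and assume that $\Sp$ is closed. Let $Y$ be an irreducible component of $\{D=0\}$ not contained in $\Sp$. Then some $M$ with $M^G=0$ persists along $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $u,v$ with $\omega(u,v)=1$. The affine function $c\mapsto\tr_M\kappa(u,v)$ vanishes on $Y$, because a commutator has trace zero. Its constant term is $\dim M\neq0$.

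(2) At each point of $Y\setminus\Sp$, the algebra $\overline\HH_c$ is non-zero and finite-dimensional. So it has a finite-dimensional simple module. There are countably many classes of finite-dimensional $G$-modules, and $Y$ is not a countable union of proper closed subsets. Hence one class occurs on a dense subset.
\end{proof}

\begin{corollary}\label{cor hyperplanes}
For $\xi\in V^*$, let $V_\xi$ be the $\omega$-orthogonal complement of $V^{G_\xi}$. If \eqref{eq P} holds for every pair $(G_\xi,V_\xi)$, then $\Sigma$ is a finite union of affine hyperplanes.
\end{corollary}

\begin{proof}
The algebra $\HH_c(G_\xi,V)$ is the tensor product of $\HH_c(G_\xi,V_\xi)$ and a Weyl algebra, so the two have the same aspherical parameters. In particular we may assume that $V^G=0$. The hypothesis passes to the pairs $(G_\xi,V_\xi)$. By induction on $\dim V$, the set $\Sp$ is a finite union of affine hyperplanes. Now apply Theorem \ref{thm det} and Lemma \ref{lem persists}.
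\end{proof}

\begin{example}\label{ex isolated}
Some hypothesis is needed in Corollary \ref{cor hyperplanes}. Let $\mu_4\subset\mathrm{SL}_2(\CC)$ be cyclic of order $4$, and let $G=\{(a,b)\in\mu_4\times\mu_4:a^2=b^2\}$ act on $\CC^2\oplus\CC^2$. Its reflections are $(-1,1)$ and $(1,-1)$, with parameters $c_1$ and $c_2$.

At $c_1=c_2=-1$, the non-trivial character $(a,b)\mapsto a^2\in\{\pm1\}$ extends to a module on which $V$ acts by zero. So this point is aspherical. By Example \ref{ex rank one}, $\Sp=\{c_1=1\}\cup\{c_2=1\}$. By Theorem \ref{thm cbh}, a non-zero finite-dimensional module can exist only if $c_1$ and $c_2$ are odd integers. Proposition \ref{prop parabolic} now shows that $(-1,-1)$ is an isolated point of $\Sigma$.
\end{example}

\part{Rectangular modules and Etingof's conjecture}

From now on $G=\Gamma_n$.

\section{Ext-groups near $k=0$}\label{s ext}

\begin{definition}
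Let $\beta$ be a positive real root. We call $\lambda$ \emph{$\beta$-generic} if $\lambda\cdot\delta=1$ and $\beta$ is the only positive real root orthogonal to $\lambda$.
\end{definition}

For such $\lambda$, Theorem \ref{thm cbh} says that $\mathbb A_\lambda$ has exactly one finite-dimensional simple module. We denote it by $U_\beta$ as well.

\begin{proposition}\label{prop ext}
Let $\lambda$ be $\beta$-generic. Every finite-dimensional $\HH_n(0,\lambda)$-module has the form $M_0=X\otimes U_\beta^{\otimes n}$ for an $S_n$-module $X$. Moreover,
\[ \Ext^{2i}(M_0,M_0)\cong\End_{S_i\times S_{n-i}}(X)\quad(0\leq i\leq n),\qquad\Ext^{\mathrm{odd}}(M_0,M_0)=0 .\]
\end{proposition}

\begin{proof}
Consider the complex $C^\bullet(\End U_\beta)$ for the algebra $\mathbb A_\lambda$. It lies in degrees $0,1,2$, and its Euler characteristic is $2$ by \eqref{eq root}. Its $H^0$ is one-dimensional by Schur's lemma. Its $H^2$ is one-dimensional by Proposition \ref{prop koszul}(2), since $\mathbb A_\lambda$ maps onto $\End U_\beta$. Hence $H^1=0$.

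So every finite-dimensional $\mathbb A_\lambda$-module is a direct sum of copies of $U_\beta$. Each factor of $\mathbb A_\lambda^{\otimes n}$ therefore acts on $M_0$ through $\End U_\beta$. This gives $M_0=X\otimes U_\beta^{\otimes n}$, with $X=\Hom_{\mathbb A_\lambda^{\otimes n}}(U_\beta^{\otimes n},M_0)$.

Since $\bigwedge V=(\bigwedge L)^{\otimes n}$, we have
\[ C^\bullet(\End M_0)=\big(\End X\otimes C^\bullet(\End U_\beta)^{\otimes n}\big)^{S_n}.\]
By the K\"unneth formula, the tensor power has no odd cohomology. Its cohomology in degree $2i$ is the permutation module on the $i$-element subsets of $\{1,\ldots,n\}$. No signs arise, because all classes have even degree. Taking invariants gives the formula.
\end{proof}

Let $\OO=\CC[[z]]$ and $K=\CC((z))$.

\begin{theorem}\label{thm ext}
Let $R\to\OO$ be a homomorphism whose reduction modulo $z$ is a point $(0,\lambda)$ with $\lambda$ $\beta$-generic. Let $\mathcal M$ be an $\HH_\OO$-module, free of finite rank over $\OO$. Write $\mathcal M/z\mathcal M=X\otimes U_\beta^{\otimes n}$ and $M_K=K\otimes_\OO\mathcal M$. Then
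\[ \dim_K\Ext^{2i}_{\HH_K}(M_K,M_K)=\dim\End_{S_i\times S_{n-i}}(X)\quad(0\leq i\leq n),\]
and the odd Ext-groups vanish.
\end{theorem}

\begin{proof}
The terms of $C^\bullet(\End_\OO\mathcal M)$ are free of finite rank, and the complex commutes with base change. Apply Lemma \ref{lem vanish} together with Propositions \ref{prop ext} and \ref{prop koszul}(3).
\end{proof}

\begin{example}
Let $X=\pi_{(l^d)}$. Its restriction to $S_i\times S_{n-i}$ is multiplicity free, with one summand for each diagram of size $i$ inside the rectangle. This is the case of the Littlewood--Richardson rule used in \cite{CZ}. So the dimensions in Theorem \ref{thm ext} are the Betti numbers of the Grassmannian of $d$-planes in $\CC^{l+d}$.
\end{example}

\section{Rectangular modules}\label{s rect}

For a positive real root $\beta$ and integers $l,d\geq1$, put
\[ Y_{\beta,l,d}=\{(k,\lambda)\in\mathfrak c:\lambda\cdot\beta=k(l-d)\}.\]
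Since $\beta$ is not proportional to $\delta$, this is a hyperplane which meets $\{k=0\}$.

\subsection{Degeneration to $k=0$}

\begin{lemma}\label{lem nonconstant}
If $M$ persists along $Y$, then $k$ is not constant on $Y$.
\end{lemma}

\begin{proof}
Suppose that $Y=\{k=k_0\}$. Then the values $c_\gamma$ on the non-trivial conjugacy classes of $\Gamma$ are free coordinates on $Y$. Let $\chi$ be the character of $M$, and let $g\in\Gamma_n$ be elliptic.

After conjugation we can write $g=g_0\gamma_1$, where $g_0$ is the product of a cycle $(1\,2\cdots p)\in S_n$ and an element acting on the last $n-p$ summands of $V$. As $g$ is elliptic, $\gamma\neq1$. Put $\mathbf x=x_1+\cdots+x_p$ and $\mathbf y=y_1+\cdots+y_p$. Since $g_0$ fixes $\mathbf x$, we have $g_0\kappa(\mathbf x,\mathbf y)=[\mathbf x,g_0\mathbf y]$. So the affine function $\chi(g_0\kappa(\mathbf x,\mathbf y))$ vanishes on $Y$.

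Let $C$ be the conjugacy class of $\gamma$. By \eqref{eq rel1} and \eqref{eq rel2}, the coefficient of $c_\gamma$ in this function is
\[ \sum_{i=1}^p\sum_{\gamma'\in C}\chi(g_0\gamma'_i)=p\,|C|\,\chi(g).\]
Indeed, the elements $g_0\gamma'_i$ are conjugate to $g$ under the cycle and the diagonal copy of $\Gamma$ in the first $p$ positions, both of which commute with $g_0$.

Thus $\chi$ vanishes on all elliptic elements. By Theorem \ref{thm cocenter}, the identity is a linear combination of elliptic elements modulo commutators. Hence $\dim M=0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem lattice}
Let $R\to\OO$ be a homomorphism. Let $M_K$ be a finite-dimensional $\HH_K$-module such that $\HH_K\to\End_KM_K$ is surjective. Then $M_K$ contains an $\HH_\OO$-stable $\OO$-lattice.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the image of $\HH_\OO$ in $\End_KM_K$. The traces of group elements lie in $\CC$, so $\tr(\mathcal B)\subset\OO$ by Theorem \ref{thm cocenter}. Choose a $K$-basis of $\End_KM_K$ inside $\mathcal B$. Then $\mathcal B$ lies in the $\OO$-span of the dual basis for the trace form, so it is finitely generated over $\OO$. Applying $\mathcal B$ to any lattice gives a stable lattice.
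\end{proof}

\subsection{Classification}

\begin{theorem}\label{thm class}
Suppose that $M$ persists along an irreducible hypersurface $Y$. Then $Y=Y_{\beta,l,d}$ and $M\cong\pi_{(l^d)}\otimes U_\beta^{\otimes n}$, for a positive real root $\beta$ and a factorization $n=ld$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem persists}(1) and \ref{lem nonconstant}, $Y$ is a hyperplane, and $Y_0=\{\lambda:(0,\lambda)\in Y\}$ is a hyperplane in $\{\lambda\cdot\delta=1\}$. The vectors of $\CC^{r+1}$ orthogonal to all of $Y_0$ form a line, and a line contains at most one positive real root. There are countably many roots. So we can choose $\lambda^0\in Y_0$ orthogonal to at most one positive real root.

\emph{Step 1: degeneration.} Let $\mathcal X$ be the variety of pairs consisting of a point $c\in Y$ and an extension of $M$ to a simple $\HH_c$-module. Its image in $Y$ is constructible and dense, so it contains a dense open set. Join $(0,\lambda^0)$ by a line to a point of this open set with $k\neq0$. Then $k$ is a coordinate on the line, and some irreducible curve in $\mathcal X$ dominates the line.

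Complete the function field of this curve at a place above $k=0$. We obtain a homomorphism $R\to\OO$ which reduces to $(0,\lambda^0)$, and an $\HH_K$-module structure on $M_K=K\otimes M$. The map $\HH_K\to\End_KM_K$ is surjective, because surjectivity is an open condition which holds at the closed points of the curve.

Let $\mathcal M$ be a lattice as in Lemma \ref{lem lattice}. Then $\mathcal M/z\mathcal M$ is an $\HH_n(0,\lambda^0)$-module with the same $\Gamma_n$-character as $M$. In particular, $\mathbb A_{\lambda^0}$ has a non-zero finite-dimensional module. By Theorem \ref{thm cbh} and the choice of $\lambda^0$, the point $\lambda^0$ is $\beta$-generic for some $\beta$. Proposition \ref{prop ext} now gives an isomorphism of $\Gamma_n$-modules $M\cong X\otimes U_\beta^{\otimes n}$.

\emph{Step 2: irreducibility.} Theorem \ref{thm ext} in degree $0$ gives
\[ \dim\End_{S_n}(X)=\dim_K\End_{\HH_K}(M_K)=1 .\]
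So $X=\pi_\mu$ for a partition $\mu$ of $n$.

\emph{Step 3: the shape.} For $w\in S_{n-1}$ we have $w\kappa(x_n,y_n)=[x_n,wy_n]$. By Lemma \ref{lem jm},
\[ \tr_X\big(w(\lambda\cdot\beta-kJ_n)\big)=0 \]
for all $(k,\lambda)\in Y$. By linearity this holds for all $w\in\CC S_{n-1}$. Let $w$ run over the primitive central idempotents. By Section \ref{ss jm}, for each corner of $\mu$ with content $m$, the equation $\lambda\cdot\beta=km$ holds on $Y$. Since $k$ does not vanish identically on $Y$, there is only one corner. Hence $\mu=(l^d)$ and $Y=Y_{\beta,l,d}$.
\end{proof}

\subsection{Existence}
The next result is due to Etingof and Montarani \cite{EM}. We restate their deformation argument with the complex \eqref{eq koszul}, so that it is available in our normalization.

\begin{proposition}\label{prop exist}
Let $n=ld$. The $\Gamma_n$-module $M=\pi_{(l^d)}\otimes U_\beta^{\otimes n}$ extends to an $\HH_n(k,\lambda)$-module for a Zariski dense set of points of $Y_{\beta,l,d}$.
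\end{proposition}

\begin{proof}
Choose a $\beta$-generic $\lambda^0$, and view $M$ as an $\HH_n(0,\lambda^0)$-module $M_0$. The rectangle has one corner, so $C^\bullet(\End M_0)$ has one-dimensional $H^2$ by Proposition \ref{prop ext}. The linear form $\tau(\eta)=\tr\eta(x_n,y_n)$ kills coboundaries, and it is non-zero on the cocycle $\omega\cdot\mathrm{id}$. So a $2$-cocycle killed by $\tau$ is a coboundary.

Let $(A,\mm)$ be the completed local ring of $Y_{\beta,l,d}$ at $(0,\lambda^0)$. Suppose that $\sigma:V\to\End M\otimes A$ is equivariant, lifts the action on $M_0$, and satisfies the relations modulo $\mm^j$, where $j\geq1$. Put $\eta(u,v)=[\sigma u,\sigma v]-\kappa(u,v)$.

Modulo $\mm^{j+1}$, this is an element of $C^2(\End M_0)\otimes\mm^j/\mm^{j+1}$. It is a cocycle by the Jacobi identity and \eqref{eq contraction}. Moreover $\tau(\eta)=-\tr_M\kappa(x_n,y_n)$, which vanishes on $Y_{\beta,l,d}$ by Lemma \ref{lem jm}. Hence $\eta\equiv d\theta$ for a cochain $\theta$ with coefficients in $\mm^j$. Then $\sigma-\theta$ satisfies the relations modulo $\mm^{j+1}$.

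In the limit we obtain a module structure over $A$. The ring $\CC[Y_{\beta,l,d}]$ embeds in $A$, so the variety of module structures on $M$ dominates $Y_{\beta,l,d}$.
\end{proof}

\begin{example}
Let $\beta$ be the simple root of $\rho_a$. On the hyperplane $\lambda_a=k(l-d)$, one can let $V$ act by zero on $\pi_{(l^d)}\otimes\rho_a^{\otimes n}$. These modules are irreducible under $\Gamma_n$, and they are the direct analogues of the Speh modules in \cite{CZ}.
\end{example}

\section{Etingof's conjecture for wreath products}\label{s proof}

\begin{theorem}\label{thm main}
For every $n\geq1$,
\begin{equation}\label{eq main}
\Sigma_n=\mathcal E_n\cup\bigcup_{ld\leq n}\ \bigcup_{\beta_0<d}Y_{\beta,l,d},
\end{equation}
where $l,d$ are positive integers and $\beta$ is a positive real root. Equivalently, Conjecture \ref{conj} holds.
\end{theorem}

\begin{proof}
The right-hand side of \eqref{eq main} is a finite union of hyperplanes. We use induction on $n$. By Lemma \ref{lem par} and the induction hypothesis, $\Sp$ is the union of $\mathcal E_n$ and the terms with $ld<n$. In particular it is closed. Theorem \ref{thm es} gives \eqref{eq P}, so $\Sigma_n=\Sp\cup\{D=0\}$ by Theorem \ref{thm det}. Thus $\Sigma_n$ is closed too.

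Let $Y$ be an irreducible component of $\{D=0\}$ not contained in $\Sp$. By Lemma \ref{lem persists}(2), a module $M$ without invariants persists along $Y$. By Theorem \ref{thm class}, we have $Y=Y_{\beta,l,d}$ and $M\cong\pi_{(l^d)}\otimes U_\beta^{\otimes n}$ with $ld=n$. Lemma \ref{lem invariants} gives $\beta_0<d$. This proves the inclusion $\subset$ in \eqref{eq main}.

Conversely, let $ld=n$ and $\beta_0<d$. By Proposition \ref{prop exist} and Lemma \ref{lem invariants}, the closed set $\Sigma_n$ contains a dense subset of $Y_{\beta,l,d}$. So it contains the whole hyperplane, and \eqref{eq main} is proved.

It remains to compare \eqref{eq main} with Conjecture \ref{conj}. Write $\beta=\alpha+N\delta$ and $m=d-l$. Then $Y_{\beta,l,d}$ has the equation $\lambda\cdot\alpha+km+N=0$. The condition $ld\leq n$ reads $d(d-m)\leq n$, or
\[ d\leq\sqrt{n+m^2/4}+m/2 .\]
It also implies $|m|\leq n-1$. As $N\leq d-1$, each $Y_{\beta,l,d}$ in \eqref{eq main} occurs in Conjecture \ref{conj}(2).

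Now take $(\alpha,m,N)$ as in Conjecture \ref{conj}(2). If $N=0$ and $\alpha$ is negative, replace $(\alpha,m)$ by $(-\alpha,-m)$. This keeps the hyperplane, and the bound on $N$ still holds because $|m|\leq n-1$. Put $\beta=\alpha+N\delta$, $d=\max(N,m)+1$ and $l=d-m$. Then $l\geq1$ and $\beta_0<d$. If $d=m+1$, then $ld=m+1\leq n$. If $d=N+1$, then $ld\leq n$ by the bound on $N$. So the hyperplane occurs in \eqref{eq main}.
\end{proof}

\begin{corollary}\label{cor gldim}
The algebra $e\HH_n(k,\lambda)e$ has finite global dimension if and only if $(k,\lambda)$ lies on none of the hyperplanes in \eqref{eq main}.
\end{corollary}

\begin{proof}
By a theorem of Bezrukavnikov \cite[Theorem 5.5]{Et}, the algebra $e\HH_ce$ has infinite global dimension exactly when $c$ is aspherical.
\end{proof}

\begin{example}
For $n=2$, a parameter is aspherical if and only if $k=-\frac12$, or $\lambda\cdot\alpha\in\{0,k,k+1\}$ for some finite root $\alpha$. For the binary icosahedral group this gives $1+120+240+240=601$ hyperplanes. The first rectangle which is neither a row nor a column is the square for $n=4$. It adds the hyperplanes $\lambda\cdot\alpha=1$.
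\end{example}

\begin{remark}
The algebra $e\HH_n(k,\lambda)e$ is a quantum Hamiltonian reduction, attached to the Hilbert scheme of $n$ points on the minimal resolution of $\CC^2/\Gamma$ \cite{EGGO,Lo12b}. For such algebras, finite global dimension is the criterion for derived localization in \cite{MN}. Corollary \ref{cor gldim} makes this criterion explicit. We do not address abelian localization, or the conjecture of \cite{BL} for other quiver varieties.
\end{remark}

\end{document}
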